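\documentclass[12pt]{iopart}
\begin{document}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\mean}[1]{\langle#1\rangle}
\newcommand{\prob}{{\rm Prob}}
\newcommand{\ap}{{\rm ap}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\w}{\omega}
\newcommand{\Ev}{{\cal E}}
\newcommand{\Rect}{{\cal R}}
\renewcommand{\e}{{\rm e}}
\eqnobysec

\title[Zero-temperature Ising dynamics in two dimensions]
{Zero-temperature Ising dynamics in two dimensions:
Exponential blocking and weights of attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The zero-temperature single-spin-flip dynamics of the Ising ferromagnet on the honeycomb lattice, and its constrained version on the square lattice, end in one of many blocked configurations. We prove that the probability for a spin to flip after time $t$ decays exponentially, for every initial density of independent spins and every non-zero initial temperature. This settles conjectures made for both lattices. For an uncorrelated initial state, the blocking time of an $N\times N$ sample is of order $\ln N$, the last flip ends an avalanche of order $\ln N$ flips, and spin correlations lie between two exponentials. On the square lattice, an exact evaluation of the weights of a family of attractors shows that no Edwards ensemble built on finitely many local observables describes the attractors. The entropy of every such ensemble exceeds the true one by an extensive amount.
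\end{abstract}

\maketitle

\section{Introduction}

Glasses, granular materials and quenched magnets usually come to rest far above their ground state, in one of a huge number of metastable states. Two questions then arise: how fast is such a state reached, and with what probability is each of them selected? Ising ferromagnets in which every spin flip must lower the energy are among the simplest systems where both questions have a sharp meaning. The chain is exactly solvable~\cite{dgl,kl}. The honeycomb and square lattices have been studied by Godr\`eche and Luck~\cite{gl}, by means of numerical simulations.

The purpose of this paper is to obtain rigorous answers on the latter two lattices. We start with the definition of the dynamics and an account of earlier work (Section~\ref{gene}). We then derive our central result, the exponential decay of the probability of a late flip, which holds on any lattice with coordination number three or four and short cycles (Section~\ref{expo}). Its consequences for the blocking time and for the spatial structure of the attractors are worked out next, together with lower bounds (Section~\ref{block}). We finally show that the Edwards hypothesis fails on the square lattice, however many local observables are used to refine it (Section~\ref{weights}). The questions left open are listed in the discussion (Section~\ref{dis}).

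\section{Descent dynamics in two dimensions: Generalities}
\label{gene}

\subsection{The model}

Spins $\s_x=\pm1$ live on a finite or infinite lattice with coordination number $z=3$ or $z=4$. In both cases a flip lowers the ferromagnetic energy if and only if the spin agrees with at most one of its neighbors. Such a spin is called {\it unstable}. Every site carries an independent Poisson clock with unit rate, and a spin flips if it is unstable when its clock ticks. For $z=3$ this is the usual zero-temperature Glauber dynamics. For $z=4$ it is the constrained dynamics of~\cite{gl}, also known as majority dynamics. The attractors are the {\it blocked} configurations, which have no unstable spin.

The initial configuration $\eta=\s(0)$ is independent of the clocks. It is called {\it uncorrelated} if its spins are independent and symmetric. Histories are right-continuous in time. With probability one, no two ticks coincide, and only finitely many ticks can influence a given spin up to a given time. Distances are graph distances. The letters $c$ and $K$ stand for positive constants whose values may change from line to line.

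Two elementary properties will be used throughout.
\begin{itemize}
\item {\it Monotonicity.}
The outcome of an update is a non-decreasing function of the spin and of its neighbors. If two histories share their clocks, $\eta'\le\eta$ therefore implies $\s'(t)\le\s(t)$ at all times.
\item {\it Frozen sets.}
A set of equal spins, each of which has at least two neighbors in the set, never changes. Examples are cycles, and {\it barbells}, i.e., two disjoint cycles joined by a path.
\end{itemize}

\subsection{Approach to the attractors}

Let $Q(t)$ be the probability that a given spin flips after time $t$. Every spin flips finitely often~\cite{nns}, so that $Q(t)\to0$. Newman and Stein~\cite{ns} suggested that the decay is exponential on the honeycomb lattice, and simulations support this~\cite{hn}. Camia, Newman and Sidoravicius~\cite{cns} conjectured it for every density $p$ of independent initial plus spins. They proved $Q(t)\le\exp(-c\sqrt{t})$ for $p$ not too close to $1/2$, where frozen cycles cut the lattice into finite pieces. They also obtained an exponential bound for a deterministic dynamics which updates the two sublattices in turn. Amir and Baldasso~\cite{ab} state the same conjecture for the square lattice, and point out that the decay of correlations in the final state is not known for all $p$ either. The range of the stretched exponential bound was enlarged in~\cite{alves}. None of these estimates for random updates covers the uncorrelated initial state.

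For that initial state, the simulations of~\cite{gl} give a mean blocking time $\mean{T_N}\approx\tau\ln N^2$ on samples of $N^2$ spins, and a spin correlation $C_n\sim\exp(-n/\xi)$. The fitted values are $\tau\approx2.49$, $\xi\approx1.27$ (honeycomb) and $\tau\approx1.84$, $\xi\approx0.79$ (square). The logarithmic law was interpreted there in terms of a dilute gas of two-level systems.

\subsection{A priori ensembles}

The Edwards hypothesis~\cite{edwards} gives equal weights to all the attractors having the observed energy. It may be refined by fixing further local observables~\cite{bfs}. On the chain it is contradicted by the factorial decay of energy correlations~\cite{dgl,gl}. No such criterion is available in two dimensions, where the ensembles are not solved and may have phase transitions~\cite{gl}. Camia~\cite{camia} used the FKG inequality to exclude the flat measure over all blocked configurations, on both lattices. He treated the ensemble at fixed energy in the case of the chain only.

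\section{Exponential decay of the probability of a late flip}
\label{expo}

By symmetry it is enough to consider flips from plus to minus. We assume that there are constants $g$ and $\eps>0$ such that every site $w$ which can be plus in $\eta$ lies on a cycle $\gamma_w$ of at most $g$ sites, with
\beq
\prob(\eta=+\hbox{ on }\gamma_w\;\vert\;\eta\hbox{ outside }\gamma_w)\ge\eps.
\label{hyp}
\eeq
On the square and honeycomb lattices we take faces as cycles. The condition then holds, for both signs, for independent spins with any density $0<p<1$. It also holds for every Ising equilibrium state at non-zero temperature, including the critical one. The constants of this section depend only on $z$, $g$ and $\eps$.

The argument has three steps. A late flip requires a long avalanche. A long avalanche requires a large forest of plus spins in $\eta$. Such a forest is unlikely, because short cycles could have been attached to it at many places.

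\subsection{Avalanches}

Suppose that $\s_x$ flips from plus to minus at time $t$. A spin is stable just after its own flip. Hence either $\s_x$ has been unstable since time 0, or it last became unstable when a neighbor flipped from plus to minus. In the second case we repeat the argument with that flip. We end up with a walk $x_0,\dots,x_k=x$ and flip times $t_0<\dots<t_k=t$, such that the spin at $x_i$ is plus and unstable throughout $[t_{i-1},t_i)$, with $t_{-1}=0$. This is the {\it avalanche} leading to the flip, and $k$ is its {\it length}.

The time $t_i$ is the first tick at $x_i$ after $t_{i-1}$. For each of the $z^k$ possible walks, the final time defined by this rule is a sum $\Gamma_{k+1}$ of $k+1$ independent exponential variables. The probability that $\s_x$ flips after time $T$, at the end of an avalanche of length $k$, is therefore at most
\beq
z^k\,\prob(\Gamma_{k+1}>T)\le\frac{z^k\,\e^{-\lambda T}}{(1-\lambda)^{k+1}}
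\qquad(0<\lambda<1).
\label{short}
\eeq
This estimate takes care of short avalanches.

\subsection{The support of a flip}

Just before time $t$, the site $x$ has at most one plus neighbor. If there is one, call it $y$, and let $s$ be the earliest time such that $x$ and $y$ are both plus throughout $[s,t)$. If there is none, let $y$ be any neighbor and set $s=t$. In any case $s$ is either 0 or a tick at $x$ or $y$. We say that the bond $(x,y)$ is {\it cut} during $[s,t)$.

Consider the space-time paths which start on $x$ just before time $t$, run backward in time along sites, jump along bonds which are not cut, and meet only plus spins. The {\it support} $A(u)$, for $0\le u<t$, is the set of sites reached at time $u$. It is a union of plus clusters, the cut bond being ignored when clusters are formed. Just before time $t$ it is reduced to $x$.

When time decreases through a value $v$, the new support $A(v^-)$ consists of the plus clusters at time $v^-$ which meet $A(v)$. Restoring the cut bond at $v=s>0$ merges no clusters, since one of its ends is minus at time $s^-$. There are thus only two kinds of backward moves.
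\begin{itemize}
\item {\it Addition.}
A spin $w$ flips from plus to minus at time $v$. It has at most one plus neighbor. If that neighbor belongs to $A(v)$, then $w$ is attached to the support as a leaf. The bond involved is not cut, because $x$ and $y$ do not flip during $(s,t)$.
\item {\it Removal.}
A spin $w\in A(v)$ flips from minus to plus at time $v$. It is deleted from the support.
\end{itemize}
These moves are finite in number, and they cannot create a cycle. The support is therefore always a forest. Moreover $y$ does not belong to it while the bond is cut, because a site can only be added when it flips. A plus cycle of $\eta$ meeting $A(0)$ would lie in one cluster, even if it used the cut bond. It would thus either be a cycle of the forest, or put $y$ into the support while the bond is cut. We have obtained a first property:

\smallskip
\noindent(I) {\it No site of $A(0)$ lies on a plus cycle of $\eta$.}
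\smallskip

The size of $A(0)$ follows from an energy balance. Let $B(u)$ be the number of lattice bonds with exactly one end in $A(u)$, so that $B(t^-)=z$. An addition increases $B$ by $z-2\ge1$. A removed site has at least $z-1$ plus neighbors. They all belong to the support, so that a removal also increases $B$ by at least $z-2$. The only exception is the possible removal of $x$ at time $s$, where $y$ is not counted, and where $B$ decreases by at most one.

Every step of the avalanche is an addition. Indeed, if $x_i\in A(t_i^-)$, then $x_i\in A(t_{i-1})$, because this spin is plus in between, and so $x_{i-1}$ is added at time $t_{i-1}$. Hence $z\abs{A(0)}\ge B(0)\ge z+k-1$, and so:

\smallskip
\noindent(II) {\it If the avalanche has length $k$, then $\abs{A(0)}\ge k/z$.}
\smallskip

The last property expresses that the support sustains itself. Fix the clocks and the data $x,y,s,t$. Define an auxiliary dynamics by one change of the rule: whenever $x$ is updated during $[s,t)$, it reads the spin at $y$ as plus. This dynamics is monotone. For an arbitrary initial configuration $\eta$, let $F(\eta)$ be the set reached at time 0 by the above paths in the auxiliary history (it is empty if $x$ is minus just before $t$). If $\eta$ does produce a flip with the data $x,y,s,t$, the true and auxiliary histories coincide before time $t$, so that $F(\eta)=A(0)$. For such an $\eta$ we claim:

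\smallskip
\noindent(III) {\it If $\eta'\le\eta$, and $\eta'$ is plus on $F(\eta)$, then $F(\eta')=F(\eta)$.}
\smallskip

Let $\s'$ be the auxiliary history issued from $\eta'$. We check that $\s'(u)$ is plus on $A(u)$, by forward induction over the ticks at the finitely many sites which ever belong to the support. Consider a tick at $w$ at time $v$. The sites of $A(v)$ other than $w$ belong to $A(v^-)$ and keep their values. Suppose that $w\in A(v)$. Every plus spin entering its update in the history $\s$ then belongs to $A(v^-)$, except for $y$ when it is seen from $x$ across the cut bond. The former spins are plus in $\s'$ by induction, and the latter is read as plus anyway. The update therefore gives plus in $\s'$ as well.

Every path of $\s$ is thus a path of $\s'$. The converse follows from $\s'\le\s$. This proves~(III).

\subsection{Distribution of the size of the support}

Keep the clocks and $x,y,s,t$ fixed. Let $\Ev$ be the set of initial configurations producing a flip with these data and an avalanche of length at least $k$. We bound its probability by resampling, in the spirit of the sprinkling arguments of percolation theory and of Kesten's pattern theorem~\cite{kesten}.

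Color the sites with $q=z^{g+1}$ colors, so that distinct sites within distance $g$ have different colors. The cycles $\gamma_w$ attached to the sites of one color are then disjoint. Choose a color, and build $\eta'$ from $\eta$ as follows. On every cycle of that color which is entirely plus, draw the spins anew, independently and uniformly. Leave all the other spins as they are. We have $\eta'\le\eta$.

Let $\gamma$ be one of these cycles, and condition on $\eta$ and $\eta'$ outside $\gamma$. By~(\ref{hyp}), the joint probability that $\eta$ is plus on $\gamma$ and that $\eta'$ shows any prescribed pattern on $\gamma$ is at least $\delta=2^{-g}\eps$. A fortiori,
\beq
\prob(\eta=+\hbox{ on }\gamma\;\vert\;\eta',\ \eta\hbox{ outside }\gamma)\ge\delta.
\label{post}
\eeq
Suppose that $\ell$ cycles of the chosen color are selected by looking at $\eta'$ only. By successive conditioning, the probability given $\eta'$ that none of them is entirely plus in $\eta$ is at most $(1-\delta)^\ell$.

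We select the cycles attached to those sites of $F(\eta')$ which have the chosen color. If $\eta\in\Ev$, property~(I) shows that no spin of $F(\eta)$ has been redrawn. Hence $F(\eta')=F(\eta)$, by~(III). None of the selected cycles is then entirely plus in $\eta$, again by~(I). Finally, by~(II), there is a color for which their number is at least $k/(zq)$. Summing over colors, we get
\beq
\prob(\Ev)\le q\,(1-\delta)^{k/(zq)},
\label{key}
\eeq
whatever the clocks.

If $x$ and its neighbors have altogether $L$ ticks before time $T$, there are at most $zL(L+1)$ choices for $y,s,t$. Averaging over the Poisson variable $L$ yields
\beq
\fl\prob(\hbox{an avalanche of length}\ge k\hbox{ reaches }x\hbox{ before time }T)
\le K(1+T)^2\,\e^{-ck}.
\label{long}
\eeq

\subsection{Late flips}

Set $\alpha=1/(4\ln(2z))$, and consider the flips of $\s_x$ during $(T,T+1]$. By~(\ref{short}) with $\lambda=1/2$, the avalanches with $k<\alpha T$ contribute a probability at most $K\e^{-T/4}$. By~(\ref{long}), the other ones contribute at most $K(2+T)^2\e^{-c\alpha T}$. Summing over $T=t,t+1,\dots$, and over both signs, we arrive at the central result of this work.

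{\it For $z=3$ or $z=4$, and for every initial state obeying~(\ref{hyp}) for both signs,}
\beq
Q(t)\le K\,\e^{-ct},
\label{main}
\eeq
{\it uniformly in the site and in the size of the system.}

This proves the conjectures of~\cite{ns,cns} for the honeycomb lattice and of~\cite{ab} for the square lattice, the cases $p=0$ and $p=1$ being trivial. The kagom\'e and diamond lattices are covered as well.

\section{Blocking time and spatial structure of the attractors}
\label{block}

We now deal with both planar lattices in parallel. The initial state is uncorrelated, unless otherwise stated. The honeycomb lattice is drawn as a brick wall: its sites are the pairs $(i,j)$ of integers, all horizontal bonds are present, and $(i,j)$ is joined to $(i,j+1)$ if $i+j$ is even. On either lattice, a rectangle of $4\times2$ sites contains a face. Finite samples have $N\times N$ sites and periodic boundary conditions, with $N$ even in the honeycomb case.

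\subsection{Fuses}

The lower bounds rely on the following initial pattern of $3n+59$ spins, which we call a {\it fuse} of length $n$.
\begin{itemize}
\item
The spins $(i,\pm1)$ are minus for $-4\le i\le n+4$. So are the spins $(i,\pm2)$ for the first four and the last four of these values of $i$.
\item
The spins $(i,0)$ are plus for $-8\le i\le n+8$. So are the spins $(i,1)$ for the first four and the last four of these values of $i$.
\end{itemize}
The stretch $0\le i\le n$ of each of the rows $j=0,\pm1$ lies on a barbell, and is therefore frozen.

The fuse is {\it lit} by reversing the spins $(0,0)$ and $(1,0)$. These two minus spins are then frozen, together with the adjacent minus rows. For $2\le i\le n$, the spins from $(i,0)$ to the plus face at the right end cannot move as long as $(i-1,0)$ is plus. Once the latter spin is minus and frozen, $(i,0)$ flips at its next tick and is frozen in turn. The spin $(n,0)$ thus flips at a time $\Gamma_{n-1}$, which only depends on the clocks along the row.

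Choose $n=l+2$, where $l$ is the integer part of $t/8$. By Stirling's formula, the probability of finding at a given place a lit fuse which is still burning at time $t\ge1$ is at least
\beq
2^{-3n-59}\,\frac{t^l}{l!}\,\e^{-t}\ge c\,t^{-1/2}\,\e^{-7t/8}.
\label{fuse}
\eeq
The exponential form of~(\ref{main}) is therefore optimal. The decay rate is moreover strictly smaller than the unit rate of a single unstable spin.

\subsection{Distribution of the blocking time}

Let $T_N$ be the time of the last flip in a finite sample. Equation~(\ref{main}) gives $\prob(T_N>t)\le KN^2\e^{-ct}$. Conversely, for $t$ of order $\ln N$, the sample has room for $cN^2/t$ disjoint fuses. The corresponding events are independent, so that
\beq
\prob(T_N\le t)\le\exp\left(-cN^2\,t^{-3/2}\,\e^{-7t/8}\right).
\eeq
{\it For every $\theta<8/7$, with probability tending to one, we thus have}
\beq
\theta\,\ln N^2\le T_N\le K\ln N^2.
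\label{time}
\eeq
Integrating the tail estimates shows that $\mean{T_N}$ obeys the same bounds for large $N$. The amplitudes $\tau$ fitted in~\cite{gl} are indeed larger than $8/7$.

We can also identify the mechanism at work. Let $k_N$ be the length of the avalanche leading to the very last flip. Take $\theta=9/8$ in~(\ref{time}) and $\lambda=9/10$ in~(\ref{short}). The probability that some flip later than $\theta\ln N^2$ has an avalanche of length at most $k$ is then bounded by $KN^{-1/40}(10z)^k$. In the other direction, sum~(\ref{long}) over the sites, with $T=K\ln N^2$. We obtain
\beq
c\ln N\le k_N\le K\ln N,
\label{aval}
\eeq
with probability tending to one. The blocking time is thus set by long sequences of flips, each one triggered by the previous one, rather than by the decay of two-level systems.

\subsection{Spin correlations}

The value of $\s_x(t)$ is determined by the initial spins and the clocks within distance $\ell$ of $x$, unless there are $\ell$ ticks at decreasing times in $[0,t]$ along a walk issued from $x$. The probability of this exception is at most
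\beq
\frac{(zt)^\ell}{\ell!}\le\e^{-\ell}\qquad\hbox{for}\quad t=\frac{\ell}{\e^2z}.
\label{cone}
\eeq
By~(\ref{main}), the final spin $\s_x(\infty)$ therefore coincides with a function of the data within distance $\ell$, except with probability $K\e^{-c\ell}$. For independent initial spins of any density, the data in disjoint balls are independent. The connected correlation of any two local observables in the attractors thus decays at least exponentially with distance.

Consider now $C_n=\mean{f_0f_n}$ on the infinite lattice, where $f_n$ is the final spin at $(n,0)$. For fixed clocks, $f_n$ is an odd, non-decreasing function of $\eta$. Let $\eta_0$ be the initial spin at the origin, and $I_n$ the probability, at fixed clocks, that reversing $\eta_0$ changes $f_n$. The conditional mean of $f_n$, given the clocks and $\eta_0$, is then $\eta_0I_n$. Harris' inequality~\cite{harris} states that bounded non-decreasing functions of independent variables have a non-negative covariance. Applying it to the other initial spins, we get
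\beq
C_n\ge\mean{I_0I_n},
\eeq
where the remaining average is over the clocks.

With probability $1/2$, the clock at $(1,0)$ ticks before the one at the origin. Assume this, and let the initial spins other than $\eta_0$ be those of a fuse of length $n\ge1$. If $\eta_0=+$, the fuse is frozen, and $f_0=f_n=+$. If $\eta_0=-$, the first tick at $(1,0)$ freezes both spins in the minus state. The following ones then turn minus in succession, and $f_0=f_n=-$. Hence $I_n\ge2^{-3n-59}$, and $I_0\ge2^{-62}$ by the case $n=1$. We conclude that
\beq
c\,8^{-n}\le C_n\le K\,\e^{-cn}.
\label{cor}
\eeq
The exponential decay seen at short distances in~\cite{gl} can cross over neither to a slower law nor to a factorial one.

\subsection{Size of the frozen structures}

Let $R$ be the smallest diameter of a cycle or barbell of equal spins passing through $x$ in the final state. It was also conjectured in~\cite{cns} that $R$ has an exponential tail, for independent initial spins of any density.

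Let $\tilde\s$ be the history with the same clocks which starts from $\eta$ on the faces meeting the ball of radius $\ell$ around $x$, and from minus spins elsewhere. We have $\tilde\s\le\s$. Since minus faces are frozen, the plus spins of $\tilde\s$ stay within distance $\ell+K$ of $x$. Its initial state obeys~(\ref{hyp}), so that Section~\ref{expo} bounds its flips from plus to minus. Take $t$ as in~(\ref{cone}). Except with probability $K\e^{-c\ell}$, the equality $\s_x(\infty)=+$ implies successively $\s_x(t)=+$, $\tilde\s_x(t)=+$, and $\tilde\s_x(\infty)=+$.

The plus spins of $\tilde\s(\infty)$ form a finite graph where all degrees are at least two. Every vertex of such a graph lies on a cycle or on a barbell, and the latter is also plus in $\s(\infty)$. Minus spins are treated likewise. The conjecture thus holds on both lattices:
\beq
\prob(R>\ell)\le K\,\e^{-c\ell}.
\eeq

\section{Weights of attractors on the square lattice: Dynamics vs.~a priori ensembles}
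\label{weights}

Let $\mu$ be the distribution of $\s(\infty)$ on the infinite square lattice, for an uncorrelated initial state. We write $\mu_\Lambda(\w)$ for the probability that $\s(\infty)$ agrees with $\w$ on a box $\Lambda$.

Any finite list of local observables fits in a window of $r\times r$ sites, for some $r\ge2$. An a priori ensemble built on their densities sees a configuration only through the number of occurrences of each $r\times r$ pattern. For every $r$, we shall construct two blocked configurations which share these numbers and have different dynamical weights.

\subsection{A family of attractors}

Our starting point is the {\it background} where the spin $(i,j)$ is minus if $i$ or $j$ is a multiple of three, and plus otherwise. It consists of plus faces separated by minus lines, and is blocked.

A {\it bundle} with parameters $m\ge1$ and $H\ge2$ is obtained by modifying the background in the rectangle
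\beq
\Rect=[0,6m]\times[-9m-3,\,3H+9m+3].
\eeq
All the spins of $\Rect$ are set to minus, except on $3m$ nested plus arches. The $k$th arch runs along column $6m+1-2k$, from row $-3k-1$ to row $3H+3k+1$. In these two rows it has horizontal arms, which extend to column $6m$ and touch plus faces of the background.

The resulting configuration is blocked. Spins outside $\Rect$ lose no agreeing neighbor, and every spin of an arch has two plus neighbors. A minus spin of $\Rect$ has two minus vertical neighbors, except in three cases, which we list for the upper half. Just above an arm, its upper and left neighbors are minus. Just below an arm, its lower and right neighbors are minus. In the top row of $\Rect$, both horizontal neighbors are minus.

Divide the plane into $3\times3$ {\it tiles} centered at the sites $(3a,3b)$. The eight boundary spins of a tile which does not meet $\Rect$ form a cycle of alternating signs. The same holds for the boundaries of the $H+1$ long tiles
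\beq
[-1,6m+1]\times[3b-1,3b+1]\qquad(b=0,\dots,H),
\eeq
each of which replaces $2m+1$ ordinary ones. We call all these cycles {\it frames}. A frame encloses a horizontal {\it segment} of $n$ alternating spins, with $n=1$ or $n=6m+1$. All the bonds between a segment and its frame are satisfied. The remaining tiles which meet $\Rect$ form two {\it caps}, whose contents do not depend on $H$.

\subsection{Factorization of the weights}

Frames are the time-reversed analogues of frozen cycles: {\it if a cycle alternates in the final state, none of its spins has ever flipped.} Otherwise the last flip on the cycle would leave the flipped spin with two unsatisfied bonds, whereas a flip leaves at most one.

Let $\w$ be the background with finitely many well-separated bundles. Let $\Lambda$ be a box made of tiles, which contains the bundles with a wide margin. Only the frames inside $\Lambda$ are considered. Group all the other sites of the lattice into {\it pockets}, by linking any two of them whose distance is at most two. A frame spin is adjacent to at most one pocket. If the frames are held fixed, the pockets evolve independently.

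The final state agrees with $\w$ on $\Lambda$ if and only if $\eta=\w$ on the frames and, with the frames held fixed, every pocket meets two conditions:
\begin{itemize}
\item its spins inside $\Lambda$ end in the state $\w$;
\item no frame spin adjacent to it is unstable at a tick of its own clock.
\end{itemize}
Different pockets involve disjoint sets of clocks and of initial spins. Therefore
\beq
\mu_\Lambda(\w)=2^{-\abs{\Lambda}}\prod_PW(P),
\label{prod}
\eeq
where $W(P)$ is $2^{\abs{P\cap\Lambda}}$ times the probability that the pocket $P$ meets both conditions.

For a pocket inside $\Lambda$, the weight $W(P)$ is the sum over its initial states of the probability of success. It is at least one, because the initial state $\w$ always succeeds. The weight of the unbounded pocket does not depend on the bundles. It is not zero, because the background on a larger rectangle bounded by minus lines is frozen, and occurs in $\eta$ with positive probability.

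Each cap forms a pocket with the segments next to it, and the weight of this pocket does not depend on $H$. Every other segment away from the boundary of $\Lambda$ is a pocket by itself, with a weight $W_n$. Increasing $H$ by one trades $2m+1$ short segments for a long one. A bundle thus multiplies the weight of the background by
\beq
\kappa_m\left(\frac{W_{6m+1}}{W_1^{2m+1}}\right)^H,
\label{bundle}
\eeq
where $\kappa_m>0$ is independent of $H$.

\subsection{Exact weight of a segment}

Call a spin of the segment {\it wrong} if it differs from $\w$. A correct spin has two satisfied vertical bonds, and never flips. A wrong spin has two unsatisfied vertical bonds. It is unstable if and only if it has a wrong neighbor or sits at an end of the segment. A frame spin has exactly two unsatisfied bonds in $\w$, and so is unstable if and only if it is adjacent to a wrong spin.

A run of wrong spins which contains neither end cannot disappear, since its last survivor is stable. Only two types of initial states can therefore succeed.
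\begin{itemize}
\item
The first $j$ and the last $k$ spins are wrong, with $j+k\le n-1$. Each run must be corrected in order, from its inner end outward. A run of length $i$ has $i$ unstable spins and $2i+1$ unstable frame neighbors, and one specific clock among these $3i+1$ must tick first. The two runs involve different clocks. The probability of success is $a_ja_k$, with
\beq
a_0=1,\qquad a_j=\prod_{i=1}^j\frac{1}{3i+1}.
\eeq
\item
All the $n$ spins are wrong. There are $3n+2$ unstable spins, frame included. The first tick among them must fall on the segment. It then leads to a state of the first type, with $j+k=n-1$.
\end{itemize}
We thus obtain
\beq
W_n=\sum_{l=0}^{n-1}b_l+\frac{b_{n-1}}{3n+2},\qquad b_l=\sum_{j+k=l}a_ja_k,
\label{wn}
\eeq
and in particular $W_1=6/5$.

The relation $(3j+1)a_j=a_{j-1}$, valid for $j\ge1$, implies
\beq
(3n+2)\,b_n=\sum_{j+k=n}\bigl((3j+1)+(3k+1)\bigr)a_ja_k\ge2b_{n-1}.
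\eeq
The last term of $W_n$ is therefore smaller than $b_n$, and so
\beq
W_n<\sum_{l=0}^nb_l<W_{n+1}<\Bigl(\sum_{j\ge0}a_j\Bigr)^2<\infty.
\eeq
The sequence $\ln W_{6m+1}$ is strictly increasing and bounded, so that it cannot be eventually convex. Hence, for infinitely many $m$,
\beq
W_{6m-5}\,W_{6m+7}<W_{6m+1}^2.
\label{concave}
\eeq

\subsection{Equal patterns and unequal weights}

Fix an $r\times r$ pattern, and count its occurrences in a bundle, in excess of those in the background. For $H\ge r$, increasing $H$ by one inserts three rows into a vertically periodic region which is taller than the window. The count changes by an amount $d(m)$, equal to the excess per three rows of an infinitely tall bundle. For $m\ge r$, increasing $m$ by one inserts six columns into a horizontally periodic region which is wider than the window. The difference $d(m+1)-d(m)$ is thus independent of $m$.

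Choose $H\ge r$, and $m>r$ obeying~(\ref{concave}). Define two blocked configurations $U$ and $V$, each with four well-separated bundles, whose parameters are
\begin{eqnarray}
U:\quad&(m-1,H+1),\ (m+1,H+1),\ (m,H),\ (m,H),\nonumber\\
V:\quad&(m-1,H),\ (m+1,H),\ (m,H+1),\ (m,H+1).
\end{eqnarray}
The counts of any pattern in $U$ and $V$ differ by $d(m-1)+d(m+1)-2d(m)=0$. Take a box $\Lambda$ as above, with a margin larger than $r+2$. The factors $\kappa$ and the powers of $W_1$ in~(\ref{bundle}) cancel, and we are left with
\beq
\frac{\mu_\Lambda(U)}{\mu_\Lambda(V)}=\frac{W_{6m-5}\,W_{6m+7}}{W_{6m+1}^2}<1.
\label{ratio}
\eeq

A canonical a priori ensemble is a Gibbs state on blocked configurations, for some effective Hamiltonian. If the latter is translation invariant, with terms fitting in the window, then $U$ and $V$ have the same effective energy. Since they agree near the boundary of $\Lambda$, they have the same probability on $\Lambda$ in every such Gibbs state, whether or not phases coexist. Therefore {\it $\mu$ is not a Gibbs state on blocked configurations for any translation-invariant Hamiltonian of finite range.}

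\subsection{Entropy}

The microcanonical version of the hypothesis asserts that $\mu$ has maximal entropy, given the densities of the chosen observables. Let $S(\mu)$ be its Shannon entropy per spin. Let $S_\ap^{(r)}$ be the largest entropy per spin among the translation-invariant measures on blocked configurations which have the same frequencies of $r\times r$ patterns as $\mu$. Prescribing fewer observables, for instance the energy alone, can only increase this number.

We use the exchange argument which underlies the Lanford--Ruelle theorem~\cite{lr}. Pave the plane with copies of $\Lambda$, and draw a configuration from $\mu$. In every box showing $U$ or $V$, choose anew between the two with a fair coin. The configuration remains blocked, and all pattern frequencies are preserved.

Set $\rho=\mu_\Lambda(U)+\mu_\Lambda(V)>0$, and let $h$ be the entropy of a coin with bias $\mu_\Lambda(U)/\rho$. We have $h<\ln2$, by~(\ref{ratio}). Consider $L$ boxes, and let $Y$ describe their contents, with $U$ and $V$ identified. The distribution of $Y$ is unchanged by the operation. The conditional entropy of the configuration given $Y$ was at most $L\rho h$, by subadditivity, and it becomes exactly $L\rho\ln2$. The new measure is periodic, and averaging it over translations does not alter its entropy per spin. {\it For every $r$, we have therefore}
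\beq
S_\ap^{(r)}-S(\mu)\ge\frac{\rho\,(\ln2-h)}{\abs{\Lambda}}>0.
\label{gap}
\eeq

\section{Discussion}
\label{dis}

The logarithmic blocking time and the exponential correlations found numerically by Godr\`eche and Luck~\cite{gl} have been established, in the form of the two-sided bounds~(\ref{time}) and~(\ref{cor}). The upper bounds rest on the exponential estimate~(\ref{main}). Trees of equal spins already appear in the treatment of synchronous updates in~\cite{cns}, where a spin joining a cluster is frozen at once. With random updates, clusters can merge and then be eroded again. This difficulty is overcome by following the support backward in time and resampling the initial state. Percolation plays no part, and this is why the symmetric and critical initial states need no separate treatment.

The two-level picture of the late stages has to be amended. The slowest objects are avalanches whose length grows with the sample, according to~(\ref{aval}). The example of the fuse shows that their contribution results from a balance between the probability of a pattern and the time needed to burn it. There is thus no reason for the amplitudes $\tau$ to be simple numbers.

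Several questions remain open. We have not shown that $T_N/\ln N^2$ and $n^{-1}\ln C_n$ have limits, and the constants in our upper bounds are far from the measured values. For $z\ge5$, a flipping spin may have two agreeing neighbors, so that the support need not be a forest. Finally, Section~\ref{weights} does not extend to the honeycomb lattice, where a blocked configuration contains no alternating cycle.

On the square lattice, the failure of the Edwards hypothesis cannot be cured by any finite number of effective temperatures conjugate to local observables. The discrepancy exhibited in~(\ref{ratio}) is nevertheless factorially small in the width of the bundles, and the resulting bound~(\ref{gap}) is tiny. These results are therefore compatible with the good numerical accuracy often reported for a priori ensembles.

\Bibliography{99}

\bibitem{dgl}
De Smedt G, Godr\`eche C, and Luck J M 2002 Eur. Phys. J. B {\bf 27} 363

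\bibitem{kl}
Krapivsky P L and Luck J M 2022 {\it Jamming and metastability in one dimension: from the kinetically constrained Ising chain to the Riviera model} arXiv:2211.12815

\bibitem{gl}
Godr\`eche C and Luck J M 2004 {\it Metastability in zero-temperature dynamics: Statistics of attractors} arXiv:cond-mat/0412077

\bibitem{nns}
Nanda S, Newman C M, and Stein D L 2000 in {\it On Dobrushin's Way (from Probability Theory to Statistical Physics)} Amer. Math. Soc. Transl. {\bf 198}

\bibitem{ns}
Newman C M and Stein D L 1999 Phys. Rev. Lett. {\bf 82} 3944

\bibitem{hn}
Howard C D and Newman C M 2003 J. Stat. Phys. {\bf 111} 57

\bibitem{cns}
Camia F, Newman C M, and Sidoravicius V 2002 in {\it In and Out of Equilibrium} Sidoravicius V ed (Boston: Birkh\"auser) p~163, arXiv:math/0111170

\bibitem{ab}
Amir G and Baldasso R 2019 {\it Percolation in majority dynamics} arXiv:1902.03349

\bibitem{alves}
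Alves C and Baldasso R 2019 {\it Sharp threshold for two-dimensional majority dynamics percolation} arXiv:1912.06524

\bibitem{edwards}
Edwards S F 1994 in {\it Granular Matter: An Interdisciplinary Approach} Mehta A ed (New York: Springer)

\bibitem{bfs}
Berg J, Franz S, and Sellitto M 2002 Eur. Phys. J. B {\bf 26} 349
\nonum
Lef\`evre A 2002 J. Phys. A {\bf 35} 9037

\bibitem{camia}
Camia F 2004 {\it A note on Edwards' hypothesis for zero-temperature Ising dynamics} arXiv:cond-mat/0410543

\bibitem{kesten}
Kesten H 1963 J. Math. Phys. {\bf 4} 960

\bibitem{harris}
Harris T E 1960 Proc. Cambridge Phil. Soc. {\bf 56} 13

\bibitem{lr}
Lanford O E and Ruelle D 1969 Commun. Math. Phys. {\bf 13} 194

\endbib
\end{document}
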